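\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage[linesnumbered,boxed,ruled,vlined]{algorithm2e}
\usepackage{hyperref}
\hypersetup{colorlinks=true,citecolor=blue,linkcolor=blue,urlcolor=blue}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\emptyset}{\varnothing}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\Pr}{\mathbf{Pr}}
\newcommand{\Cov}{\mathbf{Cov}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\blam}{\boldsymbol{\lambda}}
\newcommand{\bbeta}{\boldsymbol{\beta}}
\newcommand{\bfeta}{\boldsymbol{\eta}}
\newcommand{\bp}{\boldsymbol{p}}
\newcommand{\mono}{\operatorname{mono}}
\newcommand{\supp}{\operatorname{supp}}
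\newcommand{\ising}{\mu^{\mathrm{Ising}}}
\newcommand{\dtv}{d_{\mathrm{TV}}}

\title{A simple near-linear time sampler for the Ising model with external field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short, self-contained proof of the theorem of Chen and Zhang that the ferromagnetic Ising model with fields $\blam\le 1-\delta$ can be sampled in near-linear time on every graph. On a graph with $n$ vertices and $m$ edges, the running time is $O_\delta(n+m\log(m/\epsilon))$ for error $\epsilon$, uniformly in the edge activities.

The sampler is the Glauber dynamics of the random cluster model, which we show mixes in $O_\delta(m\log m)$ steps. The proof establishes, with a constant independent of the graph, a covariance inequality that Feng, Guo and Zhang introduced for zero field. It compares two independent configurations and exchanges them between randomly marked vertices.
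\end{abstract}

\maketitle

\section{Introduction}

Let $G=(V,E)$ be a simple graph with $n$ vertices and $m\ge1$ edges. Given \emph{edge activities} $\bbeta\in(1,+\infty)^E$ and \emph{external fields} $\blam\in[0,1]^V$, the \emph{ferromagnetic Ising model} is the distribution
\[
  \forall U\subseteq V,\qquad \ising(U)\ \propto\ \prod_{e\in\mono(U)}\beta_e\prod_{v\in U}\lambda_v ,
\]
where $\mono(U)$ consists of the edges with both ends or neither end in $U$.

Polynomial time samplers for this model go back to Jerrum and Sinclair~\cite{JS93} and Randall and Wilson~\cite{RW99}. They work with the subgraph-world model. Guo and Jerrum~\cite{GJ18} transferred the analysis to the Glauber dynamics of the random cluster model, and Feng, Guo and Wang~\cite{FGW23} extended it to nonzero fields. When the fields are bounded away from $1$ and the maximum degree $\Delta$ is bounded, spectral independence gives near-linear mixing for both models~\cite{CLV24,FGW23}.

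Chen and Zhang~\cite{CZ23} removed the degree restriction. Their sampler simulates the field dynamics by an inner Glauber dynamics. Its analysis needs spectral independence, obtained from a recursive coupling, an entropy factorization theorem, a separate mixing bound at very low temperature, and a dynamic connectivity data structure. Feng and Yang~\cite{FY25} later showed that the Glauber dynamics alone, started from the full edge set, mixes in near-linear time. They did so by comparing it with the field dynamics, so their proof also rests on entropy decay and on mixing at very low temperature. The parallel samplers of~\cite{CLYZ25,HKL26} pass through the same low-temperature regime.

For zero field, that is $\blam=\one$, Feng, Guo and Zhang~\cite{FGZ26} recently found an elementary argument. They bound the covariance between an increasing function and the number of open edges by $2nm$ times the Dirichlet form, and deduce mixing in $O(nm\log m)$ steps. The factor $n$ keeps this from being near-linear, which suggests the following question.

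\begin{center}
\textit{Can an external field be used directly to give an elementary proof of near-linear time sampling?}
\end{center}

We show that it can.

\begin{theorem}\label{thm:main}
Let $\delta\in(0,1)$, $\bbeta\in(1,+\infty)^E$ and $\blam\in[0,1-\delta]^V$. For every $\epsilon\in(0,1/2)$, one can generate a random set $U\subseteq V$ with $\dtv(U,\ising)\le\epsilon$ in worst-case time
\[
  O\bigl(n+\delta^{-12}\,m\log(m/\epsilon)\bigr).
\]
Moreover, one can sample exactly from $\ising$ in expected time $O(n+\delta^{-12}m\log(2m))$.
\end{theorem}

\begin{remark}
This implies the main theorem of~\cite{CZ23}, which assumes in addition that $\bbeta\ge1+\delta_\beta$ and gives time $m(\log n)^{O_{\delta_\beta,\delta}(1)}$. That bound leaves implicit the time spent on isolated vertices and the dependence on $\epsilon$; the algorithm behind it has two nested loops, each of length at least proportional to $\log(1/\epsilon)$. Fields bounded away from $1$ from above are covered by replacing $U$ with $V\setminus U$, which inverts $\blam$. Parallel edges can be merged by multiplying their activities. We count arithmetic operations and uniform random draws at unit cost.
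\end{remark}

Table~\ref{tab:comparison} lists the running times at constant error.

\begin{table}[h]
\centering
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|c|c|c|}
\hline
reference & time & parameters\\
\hline
\cite{CLV24,FGW23} & $O_{\Delta,\delta_\beta,\delta}(m)\cdot(\log n)^{O(1)}$ & bounded degree, $\blam\le1-\delta$\\
\hline
\cite{CZ23} & $m(\log n)^{O_{\delta_\beta,\delta}(1)}$ & $\bbeta\ge1+\delta_\beta$, $\blam\le1-\delta$\\
\hline
\cite{FY25} & $O_{\delta_\beta,\delta}(m)\cdot(\log n)^{O(1)}$ & $\bbeta\ge1+\delta_\beta$, $\blam\le1-\delta$\\
\hline
\cite{FGZ26} & $\widetilde O_\beta(n^2)$ & constant $\beta>1$, $\blam=\one$\\
\hline
Theorem~\ref{thm:main} & $O_\delta(m\log n)$ & $\bbeta>1$, $\blam\le1-\delta$\\
\hline
\end{tabular}
\medskip
\caption{Ising samplers on graphs without isolated vertices.}
\label{tab:comparison}
\end{table}

Through the Edwards--Sokal coupling, Theorem~\ref{thm:main} comes from a mixing bound for the random cluster model, which is defined in Section~\ref{sec:models}.

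\begin{theorem}\label{thm:mix}
Let $\bp\in(0,1)^E$, $\blam\in[0,1-\delta]^V$ and $K=4(2/\delta)^{10}$. The Glauber dynamics of the random cluster model with these parameters satisfies
\[
  \forall\epsilon\in(0,1),\qquad T_{\mathrm{mix}}(\epsilon)\le\lceil Km\log(m/\epsilon)\rceil .
\]
\end{theorem}

The order $m\log m$ cannot be improved, by coupon collecting on a graph of disjoint edges. To our knowledge it was not known for unbounded degree.

The proof has one substantial step, the covariance inequality in Lemma~\ref{lem:cov}. We take two independent configurations and split the set where their parities differ into paths and cycles. These may be long. However, the field allows us to mark each vertex with probability at least $(\delta/2)^2$ in such a way that exchanging the two configurations between consecutive marks preserves their joint law. The lengths of the resulting pieces have geometric tails \emph{whatever the two configurations are}, and this gives a constant independent of the graph. None of the four ingredients of~\cite{CZ23} listed above is needed. The only outside result we use is coupling from the past, and only for the exact sampler.

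The closest earlier work is~\cite{FGZ26}. The form of Lemma~\ref{lem:cov}, which they call a \emph{monotone edge-count Poincar\'e inequality}, its use to bound the mixing time, and the plan of proving it by flipping cycles between two copies all appear there. Unwinding paths and cycles one edge at a time is due to Jerrum and Sinclair~\cite{JS93}; see also~\cite{GJ18,McQ13}. Exchanging two copies is the idea of the switching lemma~\cite{GHS70,Aiz82}. The three-valued configurations that we exchange form the grand model of~\cite{FGW23}, which extends a coupling of Grimmett and Janson~\cite{GJ09}. That a field stops a path at each new vertex with constant probability also underlies the coupling in~\cite{CZ23} and random current proofs of exponential decay such as~\cite{Ott20}. What we add is the marking argument of Section~\ref{sec:cov}, and the observation in Section~\ref{sec:update} that a local search performs each update in constant expected time.

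\subsection{Open problems}
Two questions are left by this argument.
\begin{itemize}
\item We have not optimized the powers of $\delta$. What is the true dependence of the mixing time on $\delta$ as $\delta\to0$?
\item In the regime of Theorem~\ref{thm:main}, the Swendsen--Wang dynamics mixes in $O(\log n)$ steps on graphs of bounded degree~\cite{CJM26}. Does this hold on all graphs? That chain is not monotone, so our argument does not apply to it.
\end{itemize}

\section{Preliminaries}

\subsection{Notation}
For a vector $\boldsymbol a$ and a set $A$ of indices, write $\boldsymbol a^A=\prod_{i\in A}a_i$. The symmetric difference of sets is denoted by $\oplus$, and $z_+=\max\{z,0\}$. For $S\subseteq E$, let $\kappa(S)$ be the set of connected components of $(V,S)$, and let $\partial S$ be the set of vertices of odd degree in $(V,S)$. A function $f:2^E\to\mathbb R$ is \emph{increasing} if $f(S)\le f(S')$ whenever $S\subseteq S'$. We write
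\[
  N(S)=|S|\qquad\text{and}\qquad \nabla_e f(S)=f(S)-f(S\setminus\{e\}).
\]

\subsection{Random cluster model, grand model, and their relations}\label{sec:models}
From now on fix $\bp\in(0,1)^E$ and $\blam\in[0,1-\delta]^V$. The \emph{random cluster model} is the distribution
\[
  \forall S\subseteq E,\qquad \mu(S)\ \propto\ \bp^S(1-\bp)^{E\setminus S}\prod_{C\in\kappa(S)}\bigl(1+\blam^C\bigr).
\]

\begin{proposition}[\cite{ES88,FGW23}]\label{prop:ES}
Suppose $p_e=1-1/\beta_e$ for all $e$. Draw $S\sim\mu$, and select each $C\in\kappa(S)$ independently with probability $\blam^C/(1+\blam^C)$. The union of the selected components has law $\ising$.
\end{proposition}

For $x\in\{0,1,2\}^E$, let $\supp x=\{e: x_e\neq0\}$ and $\partial x=\partial\{e:x_e=1\}$. The \emph{grand model} is the distribution
\[
  \forall x\in\{0,1,2\}^E,\qquad \pi(x)\ \propto\ \bfeta^{\partial x}\prod_{e\in E}w_e(x_e),
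\]
where $w_e(0)=1-p_e$, $w_e(1)=w_e(2)=p_e/2$, and
\[
  \eta_v=\frac{1-\lambda_v}{1+\lambda_v}\in[\theta,1],\qquad \theta:=\delta/2 .
\]

\begin{proposition}[\cite{GJ09,FGW23}]\label{prop:grand}
If $x\sim\pi$, then $\supp x\sim\mu$.
\end{proposition}

Both propositions follow by expanding a product; the proofs are in Appendix~\ref{app:models}.

\subsection{Glauber dynamics and mixing time}\label{sec:glauber}
For $e=uv$ and $S\subseteq E$, let $C_u$ and $C_v$ be the components of $u$ and $v$ in $(V,S\setminus\{e\})$. By the definition of $\mu$, the conditional probability that $e$ is present, given the configuration $S\setminus\{e\}$ on the other edges, is
\begin{equation}\label{eq:q}
  q_e(S)=\frac{p_e}{1+(1-p_e)h_e(S)},\qquad\text{where}\quad
  h_e(S)=\begin{cases}
    0&\text{if }C_u=C_v,\\[2pt]
    \dfrac{\blam^{C_u}+\blam^{C_v}}{1+\blam^{C_u}\blam^{C_v}}&\text{otherwise.}
  \end{cases}
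\end{equation}
On $[0,1]^2$, the function $(a+b)/(1+ab)$ and its two partial derivatives take values in $[0,1]$. Adding edges to $S$ can only enlarge or merge $C_u$ and $C_v$, so it can only decrease $h_e$. Hence $q_e$ is increasing, and
\begin{equation}\label{eq:closed}
  1-p_e\ \le\ 1-q_e(S)\ \le\ 2(1-p_e).
\end{equation}

One step of the \emph{Glauber dynamics} from $X\subseteq E$ draws $e\in E$ and $r\in[0,1]$ uniformly and independently. It moves to $X\cup\{e\}$ if $r<q_e(X)$, and to $X\setminus\{e\}$ otherwise. Its transition matrix $P$ is reversible with respect to $\mu$. The \emph{mixing time} $T_{\mathrm{mix}}(\epsilon)$ is the least $t$ such that $\dtv(P^t(S,\cdot),\mu)\le\epsilon$ for all $S$, where $\dtv$ is the total variation distance.

Since $q_e$ is increasing, copies of the chain that use the same draws $(e,r)$ preserve inclusion. In particular, $Pf$ is increasing whenever $f$ is. Let $X_t^+$ and $X_t^-$ be the copies started from $E$ and from $\emptyset$. Every other copy lies between them, including a stationary one, so
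\begin{equation}\label{eq:sandwich}
  \max_{S\subseteq E}\dtv(P^t(S,\cdot),\mu)\ \le\ \Pr[X_t^+\ne X_t^-]\ \le\ \E|X_t^+|-\E|X_t^-| .
\end{equation}

Write $\langle f,g\rangle=\E_\mu[fg]$. The \emph{Dirichlet form} is $\mathcal E(f,g)=\langle f-Pf,g\rangle$. By reversibility it equals the sum of $\mu(S)P(S,S')(f(S)-f(S'))(g(S)-g(S'))$ over unordered pairs $\{S,S'\}$. For increasing $f$, taking $S'=S\setminus\{e\}$ and using~\eqref{eq:closed} gives
\begin{equation}\label{eq:dirichlet}
  \mathcal E(f,N)=\frac1m\sum_{e\in E}\E_\mu\bigl[(1-q_e)\nabla_ef\bigr]\ \ge\ \frac1m\sum_{e\in E}(1-p_e)\,\E_\mu[\nabla_ef].
\end{equation}

\section{Proof outline}

We state two lemmas and derive the theorems from them. The lemmas are proved in Sections~\ref{sec:cov} and~\ref{sec:update}.

\subsection{Mixing of the Glauber dynamics}

\begin{lemma}[covariance inequality]\label{lem:cov}
For every increasing $f:2^E\to\mathbb R$,
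\[
  \Cov_\mu(f,N)\ \le\ K\sum_{e\in E}(1-p_e)\,\E_\mu[\nabla_ef],\qquad\text{where }K=4\theta^{-10}.
\]
\end{lemma}

The deduction of the mixing bound follows~\cite{FGZ26}.

\begin{proof}[Proof of Theorem~\ref{thm:mix}]
For increasing $f$, Lemma~\ref{lem:cov} and~\eqref{eq:dirichlet} give
\[
  \Cov_\mu(Pf,N)=\Cov_\mu(f,N)-\mathcal E(f,N)\le\Bigl(1-\frac1{Km}\Bigr)\Cov_\mu(f,N).
\]
Since $Pf$ is again increasing, this can be iterated. Take
\[
  f(S)=\frac{\one[S=E]}{\mu(E)}-\frac{\one[S=\emptyset]}{\mu(\emptyset)},
\]
which is increasing and has mean zero. By reversibility, $\Cov_\mu(P^tf,N)=\langle f,P^tN\rangle=\E|X_t^+|-\E|X_t^-|$, and this equals $m$ at $t=0$. Therefore
\begin{equation}\label{eq:coalesce}
  \Pr[X_t^+\neq X_t^-]\le\E|X_t^+|-\E|X_t^-|\le m\,\e^{-t/(Km)},
\end{equation}
and the theorem follows from~\eqref{eq:sandwich}.
\end{proof}

\subsection{The sampler}
The sampler is Algorithm~\ref{alg:main}. The comparison in its loop can be decided without computing $q_e(X)$.

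\begin{algorithm}[h]
\SetKwInOut{Input}{input}
\SetKwInOut{Output}{output}
\Input{graph $G=(V,E)$, parameters $\bbeta\in(1,+\infty)^E$, $\blam\in[0,1-\delta]^V$, $\epsilon\in(0,1/2)$}
\Output{a random set $U\subseteq V$}
set $p_e\gets1-1/\beta_e$ for all $e$, $X\gets\emptyset$, and $T\gets\lceil Km\log(2m/\epsilon)\rceil$\;
\For{$t\gets1$ \KwTo $T$}{
  draw $e\in E$ and $r\in[0,1]$ uniformly\;
  \leIf{$r<q_e(X)$}{$X\gets X\cup\{e\}$}{$X\gets X\setminus\{e\}$}
}
select each $C\in\kappa(X)$ independently with probability $\blam^C/(1+\blam^C)$\;
\Return{the union $U$ of the selected components}
\caption{Ising sampler}\label{alg:main}
\end{algorithm}

\begin{lemma}[cost of an update]\label{lem:update}
With $X$ stored as adjacency lists, a step of the Glauber dynamics can be carried out exactly. For every $X$ and $e$, its cost $c$ is always $O(m)$, and $\E[c^2]=O(\delta^{-4})$ over the choice of $r$.
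\end{lemma}

\begin{proof}[Proof of the first part of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:mix} and Proposition~\ref{prop:ES}, the output of Algorithm~\ref{alg:main} is within distance $\epsilon/2$ of $\ising$. The work outside the loop is $O(n+m)$.

By Lemma~\ref{lem:update}, each step costs at most some $B=O(m)$, and given the past its expected cost is at most some $b=O(\delta^{-2})$. Let $W$ be the total cost of the loop. Since $\e^z\le1+2z$ on $[0,1]$, we have $\E[\e^{W/B}]\le\e^{2bT/B}$. By Markov's inequality, $W$ exceeds
\[
  2bT+B\log(2/\epsilon)=O\bigl(\delta^{-12}m\log(m/\epsilon)\bigr)
\]
with probability at most $\epsilon/2$. If this budget is exceeded, stop and return $\emptyset$. The total error is at most $\epsilon$.
\end{proof}

The exact sampler is a routine application of coupling from the past; see Appendix~\ref{app:exact}.

\section{Covariance inequality for the random cluster model}\label{sec:cov}

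This section proves Lemma~\ref{lem:cov}. Let $x,y\sim\pi$ be independent, and let
\[
  D=\{e\in E: x_e+y_e\text{ is odd}\},\qquad\text{so that}\qquad\partial D=\partial x\oplus\partial y .
\]
For $F\subseteq E$, let $(x^F,y^F)$ be the pair obtained by exchanging $x_e$ and $y_e$ for all $e\in F$. This operation is an involution. It preserves $D$ and $\prod_ew_e(x_e)w_e(y_e)$, and
\begin{equation}\label{eq:parity}
  \partial(x^F)=\partial x\oplus\partial(F\cap D),\qquad \partial(y^F)=\partial y\oplus\partial(F\cap D).
\end{equation}

\subsection{Cutting paths at marked vertices}
Every $D\subseteq E$ is an edge-disjoint union of simple cycles and of simple paths with both ends in $\partial D$. Indeed, first remove cycles until a forest is left, which changes no parity. Then repeatedly remove a path between two leaves, which turns two odd vertices into even ones and changes no other parity.

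For each $D$, fix such a decomposition, and add every edge of $E\setminus D$ as a path of length one. This partitions $E$ into \emph{strands}. Fix a direction on each strand and a base vertex on each cycle. A \emph{segment} is a walk of one or more distinct edges along a strand, in its direction; on a cycle it may start at any vertex. Let $\Gamma(D)$ be the set of segments. We use a segment also to denote its set of edges. The following are immediate.
\begin{enumerate}
\item[(S1)] A segment of length $\ell$ has $\ell-1$ distinct interior vertices.
\item[(S2)] Each edge lies in at most $\ell$ segments of length $\ell$.
\item[(S3)] If $F$ is an initial part of a segment, then $|\partial(F\cap D)|\le2$.
\end{enumerate}

Let $R$ contain each vertex $v$ with probability $\eta_v^2$, independently of the other vertices and of $(x,y)$. The set of \emph{marked} vertices is
\[
  M=\partial x\cup\partial y\cup R .
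\]
Cut every strand at all its marked vertices, and cut each cycle without marks at its base vertex. This partitions $E$ into segments, called \emph{pieces}, which depend only on $(D,M)$. For a fixed walk $\gamma$, let $I_\gamma$ be the indicator that $\gamma$ is a piece.

\begin{lemma}[exchange]\label{lem:exchange}
For every walk $\gamma$ and every function $\phi$,
\begin{gather}
  \E\bigl[I_\gamma\,\phi(x,y)\bigr]=\E\bigl[I_\gamma\,\phi(x^\gamma,y^\gamma)\bigr],\label{eq:symmetry}\\
  \E[I_\gamma\mid x,y]\le(1-\theta^2)^{|\gamma|-1}\,\one[\gamma\in\Gamma(D)].\label{eq:tail}
\end{gather}
\end{lemma}

\begin{proof}
We compute the law of $(x,y,M)$ vertex by vertex. A vertex in exactly one of $\partial x,\partial y$ has weight $\eta_v$ and is always marked. A vertex in both has weight $\eta_v^2$ and is always marked. A vertex in neither has weight $1$ and is marked with probability $\eta_v^2$. Thus a marked vertex outside $\partial D$ contributes $\eta_v^2$ in either case, and the probability of $(x,y,M)$ is proportional to
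\[
  \one[\partial x\cup\partial y\subseteq M]\ \prod_{e\in E}w_e(x_e)w_e(y_e)\prod_{v\in\partial D}\eta_v\prod_{v\in M\setminus\partial D}\eta_v^2\prod_{v\notin M}(1-\eta_v^2).
\]
With $M$ held fixed, any exchange preserves the pieces and all factors here except possibly the indicator. A piece $\gamma$ is an edge outside $D$, a whole cycle, or a path in $D$ with both ends in $M$; in the last case we use $\partial D\subseteq M$. So $\partial(\gamma\cap D)\subseteq M$, and by~\eqref{eq:parity} the exchange on $\gamma$ preserves the indicator too. Hence $(x,y,M)\mapsto(x^\gamma,y^\gamma,M)$ is a probability-preserving involution of the event $\{I_\gamma=1\}$, which proves~\eqref{eq:symmetry}.

If $\gamma$ is a piece, then $\gamma\in\Gamma(D)$ and no interior vertex of $\gamma$ lies in $R$. Since $R$ is independent of $(x,y)$, property (S1) gives~\eqref{eq:tail}.
\end{proof}

\subsection{Exchanging one edge at a time (proof of Lemma~\ref{lem:cov})}
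We write $f(x)$ for $f(\supp x)$, and likewise for $N$ and $\nabla_ef$. Sums over $\gamma$ range over the finite set of walks that are segments for some $D$. Put
\[
  d_\gamma=|\gamma\cap\supp x|-|\gamma\cap\supp y|\qquad\text{and}\qquad a_\ell=\ell(1-\theta^2)^{\ell-1}.
\]
By Proposition~\ref{prop:grand}, and because the pieces partition $E$,
\[
  \Cov_\mu(f,N)=\E\bigl[f(x)(N(x)-N(y))\bigr]=\sum_\gamma\E\bigl[I_\gamma\, f(x)\,d_\gamma\bigr].
\]
The exchange on $\gamma$ negates both $d_\gamma$ and $f(x)-f(x^\gamma)$, and $|d_\gamma|\le|\gamma|$. Applying~\eqref{eq:symmetry} twice,
\[
  \E[I_\gamma f(x)d_\gamma]
  =\frac12\,\E\bigl[I_\gamma(f(x)-f(x^\gamma))d_\gamma\bigr]
  \le\frac{|\gamma|}2\,\E\bigl[I_\gamma|f(x)-f(x^\gamma)|\bigr]
  =|\gamma|\,\E\bigl[I_\gamma(f(x)-f(x^\gamma))_+\bigr].
\]
Now~\eqref{eq:tail} removes the marks:
\begin{equation}\label{eq:step1}
  \Cov_\mu(f,N)\le\sum_\gamma a_{|\gamma|}\,\E\bigl[\one[\gamma\in\Gamma(D)]\,(f(x)-f(x^\gamma))_+\bigr].
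\end{equation}

Pass from $x$ to $x^\gamma$ by exchanging the edges of $\gamma$ in order. Let $\gamma_{<e}$ be the set of edges of $\gamma$ that precede $e$. As $f$ is increasing, the step at $e$ can lower $f$ only if $y_e=0$, and then it lowers $f$ by $\nabla_ef(x^{\gamma_{<e}})\ge0$. Therefore
\begin{equation}\label{eq:step2}
  (f(x)-f(x^\gamma))_+\le\sum_{e\in\gamma}\one[y_e=0]\,\nabla_ef(x^{\gamma_{<e}}).
\end{equation}

Fix $\gamma$ and $e\in\gamma$, and let $F=\gamma_{<e}$. The bijection $(x,y)\mapsto(x^F,y^F)$ preserves $D$ and $y_e$. When $\gamma\in\Gamma(D)$, it changes each of $\partial x$ and $\partial y$ in at most two vertices, by~\eqref{eq:parity} and (S3). Then $\pi(x)\pi(y)\le\theta^{-4}\pi(x^F)\pi(y^F)$, and changing variables gives
\begin{equation}\label{eq:step3}
  \E\bigl[\one[\gamma\in\Gamma(D),\,y_e=0]\,\nabla_ef(x^F)\bigr]\le\theta^{-4}\,\E\bigl[\one[\gamma\in\Gamma(D),\,y_e=0]\,\nabla_ef(x)\bigr].
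\end{equation}

Finally, (S2) shows that for every $D$ and $e$,
\[
  \sum_{\gamma\in\Gamma(D):\,e\in\gamma}a_{|\gamma|}\le\sum_{\ell\ge1}\ell^2(1-\theta^2)^{\ell-1}=\frac{2-\theta^2}{\theta^6}\le2\theta^{-6}.
\]
Combining this with~\eqref{eq:step1}, \eqref{eq:step2}, \eqref{eq:step3} and the independence of $x$ and $y$, we obtain
\[
  \Cov_\mu(f,N)\le2\theta^{-10}\sum_{e\in E}\Pr[y_e=0]\;\E_\mu[\nabla_ef].
\]
By~\eqref{eq:closed}, $\Pr[y_e=0]=\E_\mu[1-q_e]\le2(1-p_e)$. This proves Lemma~\ref{lem:cov}.\qed

\section{Updates by local search}\label{sec:update}

The idea is the standard one of approximating a probability only until it can be compared with the uniform variable $r$.

\begin{proof}[Proof of Lemma~\ref{lem:update}]
Keep the adjacency lists of $(V,X)$ doubly linked, with pointers from each edge to its two entries. An insertion or deletion then takes constant time. To update $e=uv$, delete it if it is present, and start separate breadth-first searches from $u$ and from $v$. In stage $k=1,2,\dots$, continue each search until it has found $k$ vertices or has ended with fewer. After stage $k$, each $C\in\{C_u,C_v\}$ is either \emph{small}, meaning that $|C|<k$ and $C$ is known, or satisfies $\blam^C\le(1-\delta)^k$.

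If both are small, compute $q_e(X)$ from~\eqref{eq:q} and finish the update. If exactly one of them, $C$, is small, then $C_u\neq C_v$, and we set $\tilde h=\blam^C$. If neither is small, we set $\tilde h=0$. In these two cases $|\tilde h-h_e(X)|\le2(1-\delta)^k$. As $q_e$ is a $1$-Lipschitz function of $h_e$, the corresponding value $\tilde q$ satisfies $|\tilde q-q_e(X)|\le2(1-\delta)^k$. If $|r-\tilde q|>2(1-\delta)^k$, then $r<q_e(X)$ holds exactly when $r<\tilde q$, and we finish the update. Otherwise we go to the next stage.

Let $L$ be the last stage; note that $L\le m+2$. The event $L>k$ forces $|r-q_e(X)|\le4(1-\delta)^k$, so $\Pr[L>k]\le8(1-\delta)^k$ and $\E[L^4]=O(\delta^{-4})$. Each search scans only edges between the at most $L$ vertices it finds, and scans each such edge at most twice. Since $G$ is simple, the cost is $O(\min\{L^2,m\})$, including the time to clear the records of the searches.
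\end{proof}

\appendix

\section{Deferred proofs}

\subsection{Proofs of Propositions~\ref{prop:ES} and~\ref{prop:grand}}\label{app:models}
Give each pair $(S,U)$ with $S\subseteq E$ and $U\subseteq V$ the weight
\[
  \bp^S(1-\bp)^{E\setminus S}\,\blam^U\,\one[S\subseteq\mono(U)].
\]
Summing over $S$ gives $\blam^U\prod_{e\notin\mono(U)}\beta_e^{-1}$, which is proportional to $\ising(U)$. The indicator says that $U$ is a union of components of $(V,S)$. So the marginal law of $S$ is $\mu$, and given $S$, the components belong to $U$ independently with the stated probabilities. This proves Proposition~\ref{prop:ES}.

Next let $\sigma_v=-1$ for $v\in U$ and $\sigma_v=1$ otherwise. Then
\[
  \one[S\subseteq\mono(U)]=\prod_{uv\in S}\frac{1+\sigma_u\sigma_v}2=2^{-|S|}\sum_{A\subseteq S}\ \prod_{v\in\partial A}\sigma_v .
\]
Multiplying by $\blam^U$ and summing over $U$ gives
\[
  \prod_{C\in\kappa(S)}\bigl(1+\blam^C\bigr)=(1+\blam)^V\,2^{-|S|}\sum_{A\subseteq S}\bfeta^{\partial A}.
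\]
Hence $\mu(S)\propto(\bp/2)^S(1-\bp)^{E\setminus S}\sum_{A\subseteq S}\bfeta^{\partial A}$. Identifying $A$ with $\{e:x_e=1\}$, this is the total weight of the configurations $x$ with $\supp x=S$. This proves Proposition~\ref{prop:grand}.\qed

\subsection{Proof of the second part of Theorem~\ref{thm:main}}\label{app:exact}
Attach an independent draw $(e_t,r_t)$ to each time $t<0$, generated when first needed. Let $T_0=\lceil Km\log(2m)\rceil$. In run $j=0,1,\dots$, start two copies of the Glauber dynamics from $E$ and $\emptyset$ at time $-2^jT_0$, and drive both to time $0$ with these draws. Stop after the first run in which they agree at time $0$. The theorem of Propp and Wilson~\cite{PW96} states that, for order-preserving updates, if this procedure stops almost surely then the common state has exactly the stationary law. Proposition~\ref{prop:ES} converts that state into a sample from $\ising$.

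By~\eqref{eq:coalesce}, the copies in run $j$ disagree with probability at most $m(2m)^{-2^j}\le2^{-2^j}$. So the procedure stops almost surely, and run $j\ge1$ is needed with probability at most $2^{-2^{j-1}}$. Let $W_j$ be the cost of run $j$, defined whether or not it is needed. Lemma~\ref{lem:update} and the triangle inequality give $\E[W_j^2]^{1/2}=O(n+\delta^{-2}2^jT_0)$. By the Cauchy--Schwarz inequality, the expected total cost is
\[
  O\bigl(n+\delta^{-2}T_0\bigr)\cdot\Bigl(1+\sum_{j\ge1}2^j\,2^{-2^{j-2}}\Bigr)=O\bigl(n+\delta^{-12}m\log(2m)\bigr).
\]
This completes the proof of Theorem~\ref{thm:main}.\qed

\end{document}
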